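\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{On the approximate controllability of semilinear wave equations
in the minimal time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider the wave equation with a globally Lipschitz nonlinearity $f(y)$ on
a bounded domain $\Omega\subset\R^n$, $n\geq2$, with a control acting in an
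arbitrary non-empty open set $\omega$. We prove that it is approximately
controllable in the energy space in every time
$T>2\sup_{x\in\Omega}\dist_\Omega(x,\omega)$. This is the threshold of the
linear theory, and it cannot be lowered. No geometric control condition is
imposed, and $f$ need not be small, analytic or of a particular sign. For
bounded Lipschitz nonlinearities, as in the sine-Gordon equation, the result
holds for every smooth Riemannian metric. Both statements follow from the fact
that a region of spacetime and its timelike envelope have reachable sets with
the same closure.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded domain and $\omega\subset\Omega$ a
non-empty open set. The equation
\begin{equation}\label{intro}
 \partial_t^2y-\Delta y+f(y)=h,\qquad y|_{\partial\Omega}=0,
\end{equation}
is called approximately controllable from $\omega$ in time $T$ if controls $h$
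supported in $(0,T)\times\omega$ can steer every state in
$H^1_0(\Omega)\times L^2(\Omega)$ arbitrarily close to every other state. For
$f=0$ the Hahn--Banach theorem turns this into a question of unique
continuation, which is answered by Holmgren's theorem. If $L$ is the supremum
of the distances, measured within $\Omega$, from points of $\Omega$ to
$\omega$, then approximate controllability holds for $T>2L$ and fails for
$T<2L$. By the theorem of Tataru (\cite{Tataru}, see also
\cite{Hormander,RZ,LL}) this remains true for smooth time-independent metrics
and potentials. In contrast to exact controllability (\cite{BLR}), no condition
on the rays of geometric optics is needed.

One would like to know whether this result survives a globally Lipschitz
nonlinearity. For the heat equation the corresponding theorem was proved by
Fabre, Puel and Zuazua (\cite{FPZ}). They write the nonlinear term as a
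potential and use a fixed point argument. For waves this method requires unique
continuation for
\[
 \partial_t^2\varphi-\Delta\varphi+a(t,x)\varphi=0
\]
with an arbitrary bounded potential $a$; see \cite{Zsurvey} for a survey of
these questions. If $n\geq2$ this property is false, even for smooth $a$. Local
counterexamples are due to Alinhac and Baouendi (\cite{AB}). Solutions of the
Dirichlet problem which vanish on $\omega$ for all times were recently
constructed by Liao, L\"u and Zhang (\cite{LLZ}) and by Filippas, Laurent and
L\'eautaud (\cite{FLL}).

The known results for large data therefore restrict the geometry, and under
these restrictions they give exact controllability. Zuazua treated the case
$n=1$ (\cite{Z93}). In higher dimensions one can handle Lipschitz and slightly
superlinear nonlinearities if $\omega$ satisfies a multiplier or
pseudoconvexity condition (see \cite{FYZ} and the references there). Defocusing
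subcritical nonlinearities were treated by Dehman, Lebeau and Zuazua
(\cite{DLZ}), in a time depending on the data. For analytic $f$, Joly and
Laurent (\cite{JL13,JL14}) reduced the assumption on $\omega$ to the geometric
control condition, and Laurent and Loyola (\cite{LaLo}) obtained nonlinear
unique continuation in the geometric control time. For certain weakly trapping
geometries there are stabilization results (\cite{JL20}). To our knowledge the
case of an arbitrary open set $\omega$ has remained open for $n\geq2$, even for
$f(y)=\sin y$.

We show that (\ref{intro}) is approximately controllable for every globally
Lipschitz $f$, every $\omega$ and every $T>2L$, and for no $T<2L$ (Theorem
\ref{main}). One may add to $f$ any bounded Lipschitz term, which can depend on
$t$, $x$ and the first derivatives of $y$. If the nonlinearity consists of such
a term only, the metric can be arbitrary. More generally, we show that controls
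in the timelike envelope of an open subset $\cO$ of spacetime can be replaced by
controls in $\cO$, with an arbitrarily small error in the final state.

The proof avoids the linearization along the trajectory to be controlled. A
function that is invariant under a family of Lorentz boosts solves the wave
equation if and only if it solves an elliptic equation, and for elliptic
equations bounded potentials do not obstruct unique continuation. This allows us
to construct boost-invariant approximate solutions whose values are prescribed
outside a set of small measure. Adding a rapidly oscillating solution of this
kind to a trajectory replaces $f$ by an average of its translates, and a wide
average of a Lipschitz function is almost affine. Then the linear theory
applies. Since the orbits of the boosts are hyperbolas of arbitrarily large
curvature, they can leave the controlled region through any timelike
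hypersurface and return to it. The oscillation can thus be switched on and off
inside that region.

Smoothing a nonlinearity by a fast auxiliary signal is known in control
engineering as dithering (\cite{ZS}), and the use of an auxiliary trajectory
that starts and ends at rest is the idea of Coron's return method
(\cite{Coron}). The passage from the local to the global statement uses the
envelope and the deformation of timelike curves employed by Strohmaier for
linear unique continuation (\cite{Strohmaier}), a form of the classical
Holmgren--John argument.

\section{The control system and its causal structure}

In this section we fix the assumptions and collect some geometric facts. All
functions are real-valued.

\subsection{The equation}

Let $(M,g)$ be a smooth Riemannian manifold without boundary of dimension
$n\geq2$, and let $\Omega\subset M$ be open, connected and relatively compact.
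We assume no regularity of $\partial\Omega$, and $\Omega=M$ is allowed if $M$ is
compact. The cylinder $Q=(0,T)\times\Omega$, with points $z=(t,x)$, carries the
Lorentzian metric $dt^2-g$ and the wave operator
$\square=\partial_t^2-\Delta_g$. We study the equation
\begin{equation}\label{eq}
 \square y+F(y)=h,\qquad F(y)=f(x,y)+b(z,y,dy),
\end{equation}
with Dirichlet boundary conditions, where $dy$ is the spacetime differential.
The function $b(z,s,\eta)$ is bounded, measurable in $z$, and Lipschitz in
$(s,\eta)$ uniformly in $z$. We assume that one of the following holds.
\begin{itemize}
 \item[(E)] $M$ is Euclidean space, and $f=f(y)$ is a globally Lipschitz
 function on $\R$.
 \item[(R)] $(M,g)$ is arbitrary, and $f(x,y)=q(x)y$ with $q\in C^\infty(M)$.
\end{itemize}
Put $\cH=H^1_0(\Omega)\times L^2(\Omega)$. The state of $y$ at time $t$ is
$Y(t)=(y(t),\partial_ty(t))$. Given $h\in L^2(Q)$ and a state at some time
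$t_0\in[0,T]$, there is a unique solution of (\ref{eq}) with
$Y\in C([0,T];\cH)$. By Duhamel's formula and Gronwall's lemma, two solutions
with sources $h$ and $\tilde h$ satisfy
\begin{equation}\label{stab}
 \sup_t\|Y(t)-\tilde Y(t)\|_\cH\leq
 C\big(\|Y(t_0)-\tilde Y(t_0)\|_\cH+\|h-\tilde h\|_{L^2(Q)}\big),
\end{equation}
where $C$ does not depend on the solutions.

For $y\in H^1(Q)$ and $w\in C_0^\infty(Q)$ we write
\[
 D_y(w)=\square w+F(y+w)-F(y)\in L^2(Q).
\]
This is the change in the source when $y$ is replaced by $y+w$. It vanishes
outside $\supp w$, and
\begin{equation}\label{cocycle}
 D_y(w+w')=D_y(w)+D_{y+w}(w').
\end{equation}

\subsection{Finite speed of propagation}

For a non-empty open set $\omega\subset\Omega$ let $d(x)$ be the infimum of the
lengths of the paths in $\Omega$ that join $x$ to $\omega$, and put
\[
 L=\sup_{x\in\Omega}d(x).
\]
This number is finite if, for instance, $\partial\Omega$ is Lipschitz.

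\begin{lem}\label{speed}
Let $y$ and $\tilde y$ be solutions of (\ref{eq}) whose sources agree outside
$(0,T)\times\omega$. If they have the same state at $t=0$, or the same state at
$t=T$, then $y(T/2)=\tilde y(T/2)$ on $\{d>T/2\}$.
\end{lem}

\begin{proof}
By time reversal it suffices to treat $t=0$. Put $v=y-\tilde y$ and
$d_T=\min(d,T)$. The function $d_T$ is bounded and locally Lipschitz, it
satisfies $|\nabla d_T|\leq1$, and it vanishes on $\omega$. For $\lambda>0$ the
energy identity therefore shows that
\[
 e_\lambda(t)=\int_\Omega e^{\lambda(d_T-t)}
 \big(|\partial_tv|^2+|\nabla v|^2+v^2\big)
\]
satisfies $e_\lambda'\leq Ce_\lambda+\|(h-\tilde h)(t)\|_{L^2}^2$ with $C$
independent of $\lambda$. Hence $e_\lambda(T/2)$ stays bounded as
$\lambda\to\infty$.
\end{proof}

\subsection{The envelope of an open set}

By a \emph{timelike deformation} we mean a smooth family of curves
\[
 \Gamma_\sigma:[t_1,t_2]\to Q,\qquad \Gamma_\sigma(t)=(t,x_\sigma(t)),
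 \qquad 0\leq\sigma\leq1,
\]
with $|\partial_tx_\sigma|<1$ and with endpoints independent of $\sigma$. A
subset of $Q$ is \emph{saturated} if it contains all the curves of a timelike
deformation as soon as it contains $\Gamma_0$. Intersections of saturated sets
are saturated. The \emph{envelope} $\cE(\cO)$ of an open set $\cO\subset Q$ is
the smallest saturated set containing $\cO$. This corresponds to the second of
the two conditions that define the envelope in \cite{Strohmaier}.

\begin{lem}\label{diamond}
The envelope of $(0,T)\times\omega$ contains every point $(t_0,x)\in Q$ with
$d(x)<t_0<T-d(x)$.
\end{lem}

\begin{proof}
There is a smooth path $c:[0,l]\to\Omega$ with $|c'|\leq1$, $c(0)\in\omega$,
$c(l)=x$ and $0<l<\min(t_0,T-t_0)$. Choose $0<t_1<t_0-l$ and $t_0+l<t_2<T$.
Choose a smooth function $\theta:[t_1,t_2]\to[0,l]$ that vanishes at both
endpoints and satisfies $\theta(t_0)=l$ and $|\theta'|<1$. Then
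$x_\sigma(t)=c(\sigma\theta(t))$ defines a timelike deformation. The curve
$\Gamma_0$ lies in $(0,T)\times\omega$, and $\Gamma_1(t_0)=(t_0,x)$.
\end{proof}

\subsection{Tubes}

Put $I=(-1,1)$ and $J=[-\frac12,\frac12]$, and write
$\xi=(\rho,\xi_2,\ldots,\xi_n)\in\R^n$. In a chart $(z_0,\ldots,z_n)$ of $Q$
consider the map
\begin{equation}\label{rindler}
 \Phi(\tau,\xi)=(\rho\sinh\tau,\ \rho\cosh\tau,\ \xi_2,\ldots,\xi_n),
 \qquad\rho>0.
\end{equation}
In case (E) we admit only inertial charts, that is, charts obtained from $(t,x)$
by a Poincar\'e transformation.

\begin{definition}\label{deftube}
Let $A$ be a connected open set with compact closure in $\{\rho>0\}$. Suppose
that $\Phi(\bar I\times\bar A)$ lies in the chart and that $\partial_\tau$ is
timelike there. Then $U=\Phi(I\times A)$ is called a tube. Given a non-empty
open set $A_0\subset A$, we call $S=\Phi(J\times(A\setminus A_0))$ the free part
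of the tube.
\end{definition}

We identify $U$ with $I\times A$. The set $U\setminus S$ consists of the two
ends of the tube and the core $I\times A_0$, and this is where controls will
act. In case (E) we have
\begin{equation}\label{box}
 \square=\rho^{-2}\partial_\tau^2-\cL,\qquad
 \cL=\Delta_\xi+\rho^{-1}\partial_\rho.
\end{equation}
The next lemma uses the assumption $n\geq2$.

\begin{lem}\label{cubes}
Let $A\subset\R^n$ be bounded, open and connected, let $A_0\subset A$ be open
and non-empty, and let $\varepsilon>0$. For all sufficiently small $\delta>0$
there is a finite union $K\subset A$ of pairwise disjoint closed cubes of
diameter at most $\delta$ such that $A\setminus K$ is connected, meets $A_0$,
and has measure less than $\varepsilon$.
\end{lem}

\begin{proof}
Take the closed cubes of a fine grid that are contained in $A$, and shrink each
slightly about its centre. Then $A\setminus K$ has small measure. It meets $A_0$
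because $A_0$ meets the grid hyperplanes. Each cube is surrounded by a thin
shell in $A\setminus K$, which is connected since $n\geq2$. A path in $A$
between two points of $A\setminus K$ can be diverted through these shells.
\end{proof}

\section{Unique continuation and approximation in tubes}

We use two uniqueness theorems. The first is elliptic (\cite{Aronszajn},
\cite[Theorem 17.2.6]{HBook}): if $\varphi\in H^2_{\rm loc}$ satisfies
$|\Delta\varphi|\leq C(|\varphi|+|\nabla\varphi|)$ in a connected open subset of
$\R^n$ and vanishes in a non-empty open set, then $\varphi=0$. The second is the
following.

\begin{theorem}[Tataru \cite{Tataru}, see also \cite{Hormander,RZ}]\label{tat}
Let $q\in C^\infty(M)$ and let $\varphi\in L^2_{\rm loc}$ solve
$(\square+q)\varphi=0$ near $p\in Q$. Let $\psi$ be smooth near $p$, with
$|\partial_t\psi(p)|\neq|\nabla\psi(p)|$. If $\varphi$ vanishes on
$\{\psi<\psi(p)\}$ near $p$, then $p\notin\supp\varphi$.
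\end{theorem}

The statement for $L^2_{\rm loc}$ solutions follows from the one for smooth
solutions. Indeed, the mollifications of $\varphi$ in $t$ are smooth solutions,
by elliptic regularity in $x$. Continuation across the level sets of
$\psi+|z-p|^2$ shows that they vanish in a fixed neighbourhood of $p$. In case
(E) we need only constant $q$, and then Theorem \ref{tat} is Holmgren's theorem.

\begin{lem}\label{linear}
Let $U$ be a tube with free part $S$, and let $q\in C^\infty(M)$. The functions
$(\square+q)w$ with $w\in C_0^\infty(U)$ are dense in $L^2(S)$.
\end{lem}

\begin{proof}
Let $\varphi\in L^2(S)$ be orthogonal to these functions, and extend it by zero
to $U$. Then $(\square+q)\varphi=0$ in $U$. Let $\Sigma\subset A$ be the
projection of $\supp\varphi$. It does not meet $A_0$, and it is closed in $A$
because $J$ is compact.

Suppose that $\Sigma\neq\emptyset$. Since $A$ is connected, $\Sigma$ has a
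boundary point in $A$. Choose $\xi^0\in A\setminus\Sigma$ so close to this point
that the closed ball about $\xi^0$ of radius $r=\dist(\xi^0,\Sigma)>0$ lies in
$A$. Then $\varphi$ vanishes for $|\xi-\xi^0|<r$, and the hypersurface
$|\xi-\xi^0|=r$ contains a point of $\supp\varphi$. The timelike field
$\partial_\tau$ is tangent to this hypersurface, which is therefore
non-characteristic. This contradicts Theorem \ref{tat}. Hence $\varphi=0$.
\end{proof}

The following nonlinear Runge theorem provides the boost-invariant approximate
solutions.

\begin{lem}\label{elliptic}
Let $A$ and $A_0$ be as in Definition \ref{deftube}. Let $f\in C^\infty(\R)$
satisfy $f(0)=0$ and $|f'|\leq\Lambda$, and put $\cN(V)=-\cL V+f(V)$. For every
$W\in L^\infty(A)$ and $\varepsilon>0$ there is a function $V\in H^2(\R^n)$ with
compact support in $A$ such that
\[
 \|\cN(V)\|_{L^2(A\setminus A_0)}<\varepsilon,\qquad
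 \big|\{\xi\in A:|V(\xi)-W(\xi)|>\varepsilon\}\big|<\varepsilon.
\]
\end{lem}

\begin{proof}
By Lusin's theorem we may assume that $W$ is continuous on $\R^n$.

\emph{Step 1: prescribing the values on cubes.} Choose a connected open set $A'$
with closure in $A$ that meets $A_0$ and satisfies
$|A\setminus A'|<\varepsilon/4$. Lemma \ref{cubes} gives a union $K\subset A'$
of cubes $K_i$ of diameter at most $\delta$ such that $X=A'\setminus K$ is
connected, meets $A_0$, and has measure less than $\varepsilon/4$. Let $\xi^i$
be the centre of $K_i$ and put $c_i=W(\xi^i)$. Choose $V^0\in C_0^\infty(A')$
with
\[
 V^0=c_i+\tfrac12f(c_i)(\xi_n-\xi^i_n)^2\quad\text{near }K_i.
\]
On $K_i$ we have $\cN(V^0)=f(V^0)-f(c_i)=O(\delta^2)$, uniformly in $i$. We fix
$\delta$ so small that
\begin{equation}\label{onK}
 \|\cN(V^0)\|_{L^2(K)}<\varepsilon/2,\qquad
 |V^0-W|<\varepsilon/2\ \text{ on }K.
\end{equation}

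\emph{Step 2: making the residual weakly small between the cubes.} For
$\lambda>0$ consider on $H^2_0(X)$ the functional
\[
 \mathcal{J}_\lambda(w)=\|\cN(V^0+w)\|^2_{L^2(X\setminus A_0)}
 +\lambda\|w\|^2_{H^2}.
\]
It is coercive. It is weakly lower semicontinuous because $f$ is Lipschitz and
$H_0^2(X)$ embeds compactly in $L^2(X)$. Let $w_\lambda$ be a minimizer, and put
\[
 \varphi_\lambda=1_{X\setminus A_0}\,\cN(V^0+w_\lambda),\qquad
 a_\lambda=f'(V^0+w_\lambda).
\]
Comparison with $w=0$ gives
$\|\varphi_\lambda\|^2_{L^2}+\lambda\|w_\lambda\|_{H^2}^2\leq C$ with $C$
independent of $\lambda$. The Euler--Lagrange equation is
\[
 \int_X\varphi_\lambda(-\cL v+a_\lambda v)\,d\xi
 =-\lambda\langle w_\lambda,v\rangle_{H^2},\qquad v\in H^2_0(X).
\]
Since $\lambda\|w_\lambda\|_{H^2}\leq\sqrt{C\lambda}$, it follows that
\begin{equation}\label{EL}
 -\Delta\varphi_\lambda+\partial_\rho(\rho^{-1}\varphi_\lambda)
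 +a_\lambda\varphi_\lambda\longrightarrow0
 \quad\text{in }H^{-2}(X)\text{ as }\lambda\to0.
\end{equation}
We pass to a sequence $\lambda\to0$ along which $\varphi_\lambda\to\varphi$
weakly in $L^2(X)$ and $a_\lambda\to a$ weakly-$*$ in $L^\infty(X)$.

Let $\theta\in C_0^\infty(X)$. By (\ref{EL}),
$(1-\Delta)(\theta\varphi_\lambda)$ is the sum of a null sequence in
$H^{-2}(\R^n)$ and a bounded sequence in $H^{-1}(\R^n)$ with fixed compact
support. It is therefore precompact in $H^{-2}(\R^n)$, and
$\theta\varphi_\lambda$ is precompact in $L^2$. Thus $\varphi_\lambda\to\varphi$
strongly in $L^2_{\rm loc}(X)$, and we can pass to the limit in the product
$a_\lambda\varphi_\lambda$. We obtain
\[
 -\Delta\varphi+\partial_\rho(\rho^{-1}\varphi)+a\varphi=0\ \text{ in }X,
 \qquad\varphi=0\ \text{ in }X\cap A_0.
\]
Elliptic regularity gives $\varphi\in H^2_{\rm loc}(X)$, and elliptic unique
continuation gives $\varphi=0$.

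\emph{Step 3: removing the residual.} Extend $w_\lambda$ and $\varphi_\lambda$
by zero. The functions $\varphi_\lambda$ tend to zero weakly in $L^2(\R^n)$ and
have supports in a fixed compact set. Hence they tend to zero in
$H^{-1}(\R^n)$, and
\[
 v_\lambda=(1-\Delta)^{-1}\varphi_\lambda\in H^2(\R^n)
\]
tends to zero in $H^1(\R^n)$. Choose $\zeta\in C_0^\infty(A)$ with $\zeta=1$ on
$A'$, and put $V_\lambda=V^0+w_\lambda-\zeta v_\lambda$. Since
$\Delta v_\lambda=v_\lambda-\varphi_\lambda$ and $f$ is Lipschitz,
\[
 \cN(V_\lambda)=\cN(V^0+w_\lambda)-\varphi_\lambda
 +O\big(|v_\lambda|+|\nabla v_\lambda|\big).
\]
Outside $A_0$ the function $\cN(V^0+w_\lambda)-\varphi_\lambda$ vanishes almost
everywhere on $X$ and on $A\setminus A'$, and it equals $\cN(V^0)$ on $K$.
Moreover $V_\lambda\to V^0$ in $L^2(K)$ and $|A\setminus K|<\varepsilon/2$. By
(\ref{onK}), $V=V_\lambda$ has the required properties for small $\lambda$ in
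our sequence.
\end{proof}

\section{The semilinear wave operator in a tube}

We now extend Lemma \ref{linear} to the nonlinear operator. We begin with the
unbounded part of the nonlinearity.

\begin{lem}\label{lipschitz}
Assume (E). Let $U$ be a tube with free part $S$, and let $y\in L^2(U)$. The
functions $\square w+f(y+w)$ with $w\in C_0^\infty(U)$ are dense in $L^2(S)$.
\end{lem}

\begin{proof}
A uniformly small change of $f$, or a small change of $y$ in $L^2(U)$, changes
$f(y+w)$ by an amount that is small in $L^2(U)$ uniformly in $w$. Adding a
constant to $f$ does not affect the claim. We may therefore assume that
$y\in C_0^\infty(U)$ and that $f$ is smooth, with $f(0)=0$ and
$|f'|\leq\Lambda$. By mollification we may also use any $w\in H^2$ with compact
support in $U$. Let $\gamma\in L^2(S)$ and $\varepsilon>0$.

\emph{Step 1: the averaged equation.} For $\ell>0$ put
\[
 f_\ell(s)=\int_0^1\big(f(s+\ell\theta)-f(\ell\theta)\big)\,d\theta
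 =\frac1\ell\int_0^s\big(f(\ell+v)-f(v)\big)\,dv.
\]
Since $|f(\ell+v)-f(v)-f(\ell)|\leq2\Lambda|v|$, we have
\[
 \Big|f_\ell(s)-\frac{f(\ell)}{\ell}\,s\Big|\leq\frac{\Lambda s^2}{\ell}.
\]
Let $\alpha\in[-\Lambda,\Lambda]$ be a limit point of $f(\ell)/\ell$ as
$\ell\to\infty$. By Lemma \ref{linear} there is $w^0\in C_0^\infty(U)$ such that
$u=y+w^0$ satisfies
$\|\square w^0+\alpha u-\gamma\|_{L^2(S)}<\varepsilon$. Since $u$ is bounded, we
can now fix $\ell$ such that
\begin{equation}\label{averaged}
 \|\square w^0+f_\ell(u)-\gamma\|_{L^2(S)}<2\varepsilon.
\end{equation}

\emph{Step 2: the oscillation and its corrector.} Let $m$ be the $1$-periodic
function with $m(\theta)=\ell\theta$ for $0\leq\theta<1$. For $j=1,2,\ldots$ put
$W_j(\xi)=m(j\rho)$, and let $V_j$ be given by Lemma \ref{elliptic} for $W=W_j$
with tolerance $1/j$. Define
\[
 \beta(z,\theta)=f\big(u(z)+m(\theta)\big)-f\big(m(\theta)\big)
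 -f_\ell\big(u(z)\big).
\]
This function is $1$-periodic in $\theta$ with mean zero. It vanishes for
$z\notin\supp u$, and it is bounded together with each of its $z$-derivatives.
As in periodic homogenization, let $a(z,\theta)$ be the periodic solution of
$\partial_\theta^2a=\beta$ with mean zero, and put $a_j(z)=j^{-2}a(z,j\rho)$.
Then $a_j\in W^{2,\infty}$ has support in $\supp u$, and (\ref{box}) gives
\[
 a_j=O(j^{-2}),\qquad\square a_j=-\beta(z,j\rho)+O(j^{-1})
\]
in $L^\infty(U)$.

\emph{Step 3: conclusion.} Choose $\chi\in C_0^\infty(I)$ with $\chi=1$ near
$J$, and put
\[
 w_j=w^0+\chi(\tau)V_j(\xi)+a_j.
\]
This function lies in $H^2$ and has compact support in $U$. On $S$ we have
$\square(\chi V_j)=\cN(V_j)-f(V_j)$ by (\ref{box}). Hence, on $S$,
\[
 \square w_j+f(y+w_j)=\square w^0+f_\ell(u)+\cN(V_j)+r_j+O(j^{-1}),
\]
where
\[
 r_j=\big(f(u+V_j)-f(V_j)\big)-\big(f(u+W_j)-f(W_j)\big).
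\]
By construction $\cN(V_j)\to0$ in $L^2(S)$. We have no bound on $V_j$, but none
is needed, because
\[
 |r_j|\leq2\Lambda\min\big(|u|,\,|V_j-W_j|\big).
\]
As $u$ is bounded and $V_j-W_j\to0$ in measure, $r_j\to0$ in $L^2(S)$. With
(\ref{averaged}) this gives
$\|\square w_j+f(y+w_j)-\gamma\|_{L^2(S)}<3\varepsilon$ for large $j$.
\end{proof}

To include the bounded term $b$, we arrange that $w$ and $dw$ are small outside
a set of small measure.

\begin{pro}\label{tube}
Assume (E) or (R). Let $U$ be a tube with free part $S$, and let $y\in H^1(Q)$.
The functions $D_y(w)$ with $w\in C_0^\infty(U)$ are dense in $L^2(S)$.
\end{pro}

\begin{proof}
For $b=0$ this is Lemma \ref{lipschitz} in case (E) and Lemma \ref{linear} in
case (R). For general $b$ it suffices to approximate the restriction to $S$ of a
function $\gamma\in C_0^\infty(U)$.

Let $\varepsilon>0$ and take $K=\bigcup K_i$ from Lemma \ref{cubes}. Let $\xi^i$
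be the centre of $K_i$, and choose functions $\theta_i\in C_0^\infty(A)$ with
disjoint supports such that $\theta_i=1$ near $K_i$. The covector $d\xi_n$
annihilates the timelike vector $\partial_\tau$, so the smooth function
$\nu=|\partial_t\xi_n|^2-|\nabla\xi_n|^2$ is negative on $\bar U$. Put
\[
 w^0=\frac{\gamma}{2\nu}\sum_i\theta_i(\xi)\,(\xi_n-\xi_n^i)^2
 \in C_0^\infty(U).
\]
On $I\times K$ we have $|w^0|+|dw^0|+|\square w^0-\gamma|\leq C\delta$, where
$C$ does not depend on $K$ or $\delta$. Since $f$ and $b$ are Lipschitz, we can
fix $\delta$ so that
\[
 \|D_y(w^0)-\gamma\|_{L^2(I\times K)}<\varepsilon.
\]
The set $U'=I\times(A\setminus K)$ is again a tube, and $S\cap U'$ is its free
part with respect to $A_0\setminus K$. We apply the case $b=0$ to $U'$, with
$y+w^0$ in place of $y$. This gives $w^1\in C_0^\infty(U')$ such that
$w=w^0+w^1$ satisfies
\[
 \|\square w+f(\cdot,y+w)-f(\cdot,y)-\gamma\|_{L^2(S\cap U')}<\varepsilon.
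\]
The two terms of $D_y(w)$ that contain $b$ contribute at most
$2\sup|b|\,|U'|^{1/2}\leq C\sqrt\varepsilon$ in $L^2(U')$. On $I\times K$ we
have $D_y(w)=D_y(w^0)$. Altogether
$\|D_y(w)-\gamma\|_{L^2(S)}\leq2\varepsilon+C\sqrt\varepsilon$.
\end{proof}

\section{Control from an open set and from its envelope}

In this section we assume (E) or (R), and $\cO\subset Q$ is open.

\begin{definition}
We say that $\cO$ governs an open set $U\subset Q$ if for every $y\in H^1(Q)$
the functions $D_y(w)$ with $w\in C_0^\infty(U)$ are dense in
$L^2(U\setminus\cO)$. We denote by $\cG$ the union of all open sets governed by
$\cO$.
\end{definition}

Clearly $\cO\subset\cG$, and a set governed by $\cO$ is governed by every larger
open set.

\begin{lem}\label{max}
The set $\cO$ governs $\cG$, and every open set governed by $\cG$ is contained
in $\cG$.
\end{lem}

\begin{proof}
Suppose that $\cO$ governs $U_1$ and that $\cO\cup U_1$ governs $U_2$. We claim
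that $\cO$ governs $U_1\cup U_2$. Given $y$ and $\gamma\in L^2(Q)$, first choose
$w_2\in C_0^\infty(U_2)$ such that $D_y(w_2)$ is close to $\gamma$ on
$U_2\setminus(\cO\cup U_1)$. Then choose $w_1\in C_0^\infty(U_1)$ such that
$D_{y+w_2}(w_1)$ is close to $\gamma-D_y(w_2)$ on $U_1\setminus\cO$. Since
$D_{y+w_2}(w_1)$ vanishes outside $U_1$, the claim follows from
(\ref{cocycle}).

In particular, finite unions of sets governed by $\cO$ are governed by $\cO$.
Thus $\cG$ is the union of an increasing sequence of such sets $U_k$. For
$\gamma\in L^2(Q)$ the norm of $\gamma$ on $\cG\setminus U_k$ tends to zero, so
$\cO$ governs $\cG$. The last assertion follows from the claim with $U_1=\cG$.
\end{proof}

The next lemma takes the place of unique continuation across timelike
hypersurfaces.

\begin{lem}\label{cross}
Let $\psi$ be smooth near $p\in Q$, with $\psi(p)=0$ and
$|\partial_t\psi(p)|<|\nabla\psi(p)|$. If $\{\psi>0\}$ is contained in $\cG$
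near $p$, then $p\in\cG$.
\end{lem}

\begin{proof}
After multiplying $\psi$ by a positive constant we can choose a chart, inertial
in case (E), in which the metric at $p$ is $dz_0^2-dz_1^2-\cdots-dz_n^2$ and
$d\psi(p)=dz_1$. For a small $\kappa>0$ we translate this chart so that
$p=(0,\kappa,0,\ldots,0)$. Then
\[
 \psi(z)=z_1-\kappa+O(|z-p|^2),\qquad d\psi(z)=dz_1+O(|z-p|),
\]
with constants independent of $\kappa$. Put $\xi^*=(\kappa,0,\ldots,0)$, so that
$p=\Phi(0,\xi^*)$ in the notation (\ref{rindler}).

For $|\tau|\leq1$ and $|\xi-\xi^*|\leq\kappa/2$ the point $\Phi(\tau,\xi)$ is
within $O(\kappa)$ of $p$, and $\partial_\tau$ has the direction
$(\cosh\tau,\sinh\tau,0,\ldots,0)$. If $\kappa$ is small, then on this set
$\partial_\tau$ is timelike and
\[
 \psi(\Phi(\tau,\xi^*))\geq\tfrac12\kappa\tau^2-C\kappa^2\tau^2
 \geq\tfrac14\kappa\tau^2,\qquad
 \partial_\rho(\psi\circ\Phi)=\cosh\tau+O(\kappa)>0.
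\]
By the first inequality there is a ball $A$ about $\xi^*$, of radius less than
$\kappa/2$, such that $\psi\circ\Phi>0$ for $\frac12\leq|\tau|\leq1$ and
$\xi\in A$. Take $\xi^1=(\rho_1,0,\ldots,0)\in A$ with $\rho_1>\kappa$. By both
inequalities, $\psi(\Phi(\tau,\xi^1))>0$ for all $|\tau|\leq1$. This remains
true for $\xi$ in a small ball $A_0\subset A$ about $\xi^1$.

We have found a tube $U\ni p$ whose free part satisfies
$U\setminus S\subset\cG$. By Proposition \ref{tube}, $\cG$ governs $U$. By Lemma
\ref{max}, $U\subset\cG$.
\end{proof}

\begin{theorem}\label{envelope}
Let $y\in H^1(Q)$, and let $\gamma\in L^2(Q)$ vanish outside $\cE(\cO)$. For
every $\varepsilon>0$ there are $w\in C_0^\infty(Q)$ and $h\in C_0^\infty(\cO)$
such that
\begin{equation}\label{replace}
 \|\gamma+D_y(w)-h\|_{L^2(Q)}<\varepsilon.
\end{equation}
Consequently, for each initial state, the final states of (\ref{eq}) reached
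with controls in $C_0^\infty(\cO)$ and those reached with $L^2$ controls
vanishing outside $\cE(\cO)$ have the same closure in $\cH$.
\end{theorem}

\begin{proof}
We first show that $\cG$ is saturated, by the method of touching tubes used in
\cite{Strohmaier}. Let $\Gamma_\sigma$ be a timelike deformation such that
$\Gamma_0$ lies in $\cG$. Choose $r_0>0$ smaller than the injectivity radius at
all points $x_\sigma(t)$, and so small that the closed balls
$\{t\}\times\bar B(x_\sigma(t),r_0)$ lie in $Q$ for all $t\in[t_1,t_2]$ and in
$\cG$ for $t=t_1,t_2$. The function
\[
 r(\sigma)=\min\Big(r_0,\ \inf\big\{\dist(x,x_\sigma(t)):
 (t,x)\in Q\setminus\cG,\ t_1\leq t\leq t_2\big\}\Big)
\]
is continuous, and $r(0)>0$.

Suppose that $0<r(\sigma)<r_0$ for some $\sigma$. Then the infimum is attained
at a point $p\in Q\setminus\cG$ whose time coordinate lies in $(t_1,t_2)$. The
function $\psi(t,x)=r(\sigma)-\dist(x,x_\sigma(t))$ is smooth near $p$, vanishes
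at $p$, and satisfies
\[
 |\partial_t\psi|\leq|\partial_tx_\sigma|<1=|\nabla\psi|.
\]
Near $p$ the set $\{\psi>0\}$ lies in $\cG$. Lemma \ref{cross} gives $p\in\cG$,
a contradiction. Hence $r=r_0$ identically, and all curves $\Gamma_\sigma$ lie
in $\cG$.

It follows that $\cE(\cO)\subset\cG$. By Lemma \ref{max} there is
$w\in C_0^\infty(\cG)$ such that $\gamma+D_y(w)$ is small in
$L^2(\cG\setminus\cO)$. This function vanishes outside $\cG$, and on $\cO$ it
can be approximated by some $h\in C_0^\infty(\cO)$. This proves
(\ref{replace}).

Now let $y$ be the solution with the given initial state and the control
$\gamma$. Then $y+w$ has the same initial and final states as $y$, and it solves
(\ref{eq}) with source $\gamma+D_y(w)$. By (\ref{stab}) and (\ref{replace}), the
solution with control $h$ ends within $C\varepsilon$ of $Y(T)$. The other
inclusion is clear.
\end{proof}

We can now prove the main result.

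\begin{theorem}\label{main}
Assume (E) or (R), and let $\omega\subset\Omega$ be open and non-empty. If
$T>2L$, then for all $Y^0,Y^1\in\cH$ and all $\varepsilon>0$ there is a control
$h\in C_0^\infty((0,T)\times\omega)$ such that the solution of (\ref{eq}) with
$Y(0)=Y^0$ satisfies
\[
 \|Y(T)-Y^1\|_\cH<\varepsilon.
\]
If $T<2L$, there is no initial state for which the final states reached with
controls in $L^2((0,T)\times\omega)$ are dense in $\cH$.
\end{theorem}

\begin{proof}
We call a solution of (\ref{eq}) with $h=0$ uncontrolled. Let $y^0$ be the
uncontrolled solution with initial state $Y^0$.

Suppose that $T>2L$, and let $y^1$ be the uncontrolled solution with final state
$Y^1$. Choose a smooth function $\chi(t)$ that equals $1$ near $[0,L]$ and $0$
near $[T-L,T]$. Then $y=\chi y^0+(1-\chi)y^1$ has initial state $Y^0$ and final
state $Y^1$. It solves (\ref{eq}) with the source
\[
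 \gamma=\chi''(y^0-y^1)+2\chi'\partial_t(y^0-y^1)
 +F(y)-\chi F(y^0)-(1-\chi)F(y^1).
\]
This function lies in $L^2(Q)$ and vanishes outside $(L,T-L)\times\Omega$. By
Lemma \ref{diamond} that slab is contained in the envelope of
$(0,T)\times\omega$. The first assertion now follows from Theorem
\ref{envelope}.

Suppose that $T<2L$. Choose a non-zero $\zeta\in C_0^\infty(\{d>T/2\})$, and let
$y^1$ be the uncontrolled solution whose state at time $T/2$ is that of $y^0$
plus $(\zeta,0)$. Call its final state $Y^1$. Let $y$ be any solution with
initial state $Y^0$ and control in $L^2((0,T)\times\omega)$, and let $\tilde y$
be the uncontrolled solution with the same final state as $y$. By Lemma
\ref{speed} we have $y^0=y=\tilde y$ at time $T/2$ on $\{d>T/2\}$. Hence
(\ref{stab}) gives
\[
 \|\zeta\|_{L^2}\leq\|y^1(T/2)-\tilde y(T/2)\|_{L^2}\leq C\|Y^1-Y(T)\|_\cH,
\]
so $Y^1$ is not in the closure of the reachable set.
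\end{proof}

\begin{exa}
Let $\Omega$ be the unit ball and $\omega$ the concentric ball of radius $r<1$.
The geometric control condition fails for every $T$. Nevertheless
(\ref{intro}) is approximately controllable for $T>2(1-r)$, for instance with
$f(y)=\max(y,0)$ or $f(y)=y^3/(1+y^2)$. By case (R), the sine-Gordon equation
$\square y+\sin y=h$ on any closed connected Riemannian manifold of dimension at
least two is approximately controllable from any non-empty open set for $T>2L$.
\end{exa}

\begin{rem}
The unbounded part $f$ cannot be allowed to depend arbitrarily on $(t,x)$. For
each $n\geq2$, the paper \cite{LLZ} gives a bounded domain with analytic
boundary, a non-empty open subset $\omega$, a bounded smooth real potential
$a(t,x)$, and a non-zero Dirichlet solution of $(\square+a)\varphi=0$ that
vanishes on $\R\times\omega$. For $f=a(t,x)y$ the quantity
$\int_\Omega(\varphi\,\partial_ty-y\,\partial_t\varphi)$ is then conserved
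whatever the control, so approximate controllability fails for every $T$.
Theorem \ref{main} does not decide the case $T=2L$, nor the case of a general
unbounded Lipschitz $f(y)$ with a curved metric.
\end{rem}

Finally we show that the growth of $f$ matters for (\ref{replace}). This
approximation property fails for every superlinear defocusing power, because of
a Morawetz estimate (\cite{Morawetz}) in which the lower order term is absorbed
as in the bounds of Keller and Osserman (\cite{Keller,Osserman}). We make no
claim about approximate controllability itself for these equations.

\begin{pro}
Let $\Omega\subset\R^n$ be a bounded domain containing the unit ball $\omega$.
Put $\cO=(0,T)\times\omega$ and $f(s)=|s|^{p-1}s$ with $p>1$. For every
non-empty open set $U\subset Q\setminus\bar\cO$ there is a function
$\gamma\in L^2(Q)$, vanishing outside $U$, which is not a limit in
$L^2(Q\setminus\cO)$ of functions $\square w+f(w)$ with $w\in C_0^\infty(Q)$.
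\end{pro}

\begin{proof}
Put $r=\max(|x|-1,0)$. For a large integer $k$ and a small $\eta>0$ let
$\psi=r^k$, $m=\eta r^{k-1}$ and $\mu=\frac12\Delta\psi-m$. For
$w\in C_0^\infty(Q)$ and $e=\square w+f(w)$, integration by parts gives
\begin{align*}
 \int_Qe\,(\nabla\psi\cdot\nabla w+\mu w)
 &=\int_Q\Big(m|\partial_tw|^2+\nabla^2\psi(\nabla w,\nabla w)
   -m|\nabla w|^2\Big)\\
 &\quad+\int_Q\Big(\big[(\tfrac12-\tfrac1{p+1})\Delta\psi-m\big]|w|^{p+1}
   -\tfrac12(\Delta\mu)w^2\Big).
\end{align*}
On $\Omega$ we have $\nabla^2\psi\geq cr^{k-1}$, $|\nabla\psi|\leq Cr^{k-1}$ and
$\mu^2+|\Delta\mu|\leq Cr^{k-4}$. If $k-4\geq2(k-1)/(p+1)$, Young's inequality
gives $r^{k-4}w^2\leq\delta r^{k-1}|w|^{p+1}+C_\delta$ for every $\delta>0$. For
small $\eta$ we conclude that
\begin{equation}\label{KO}
 \int_Qr^{k-1}\big(|\partial_tw|^2+|\nabla w|^2+|w|^{p+1}\big)
 \leq C\big(1+\|e\|^2_{L^2(Q\setminus\cO)}\big).
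\end{equation}

Take $(t_0,x_0)\in U$ and a unit vector $v\perp x_0$. Let $\beta_0$ be a smooth
function with $\beta_0(0)=1$ and support in a small ball about $0$, and put
\[
 \beta(t,x)=\beta_0\big(x-x_0-(t-t_0)v\big),\qquad
 \varphi_j=\beta\cos j(t-v\cdot x).
\]
Then $r$ has a positive lower bound on $\supp\beta$, and
$\square\varphi_j=(\square\beta)\cos j(t-v\cdot x)$.

If the proposition were false, there would be $w_j\in C_0^\infty(Q)$ such that
$e_j=\square w_j+f(w_j)$ satisfies $e_j-1_U\varphi_j\to0$ in
$L^2(Q\setminus\cO)$. Then $\int_Qe_j\varphi_j\to\frac12\int_U\beta^2>0$. On the
other hand,
\[
 \int_Qe_j\varphi_j
 =\int_Q\big(w_j\,\square\beta+f(w_j)\beta\big)\cos j(t-v\cdot x).
\]
By (\ref{KO}) the functions $w_j$, extended by zero, are bounded in
$H^1\cap L^{p+1}$ near $\supp\beta$. By Rellich's theorem and interpolation, the
sequence $w_j\,\square\beta+f(w_j)\beta$ is precompact in $L^1(Q)$. The
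Riemann--Lebesgue lemma now shows that the integral tends to zero, a
contradiction.
\end{proof}

\end{document}
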